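\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[utf8]{inputenc}

\newcommand{\pb}{\mathbb{P}}\newcommand{\cb}{\mathbb{C}}
\newcommand{\kb}{\mathbb{K}}\newcommand{\fb}{\mathbb{F}}\newcommand{\eb}{\mathbb{E}}
\newcommand{\oc}{\mathcal{O}}\newcommand{\lc}{\mathcal{L}}
\newcommand{\ca}{\mathcal{A}}\newcommand{\cc}{\mathcal{C}}\newcommand{\cd}{\mathcal{D}}
\newcommand{\ch}{\mathcal{H}}\newcommand{\cj}{\mathcal{J}}\newcommand{\cn}{\mathcal{N}}
\newcommand{\rc}{\mathcal{R}}\newcommand{\cs}{\mathcal{S}}\newcommand{\cu}{\mathcal{U}}
\newcommand{\cz}{\mathcal{Z}}\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
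\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Families of hypersurfaces of general type without sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Zariski general, moving enough family of hypersurfaces of degree $d$ in $\pb^{n+1}$ has no section at all if $n\geq2$ and $d\geq n+4$, or if $n\geq 100$ and $d=n+3$. This follows from a uniform height inequality, whose only exceptions lie on rational curves of degree at most $(n-3)/(d-n-2)$.
\end{abstract}
\maketitle

\section{Introduction}

The theorem of Manin~\cite{manin} and Grauert~\cite{grauert} on sections of families of curves is the first case of a conjecture of Lang~\cite{lang}.

\begin{conj}[Lang]
Consider a projective family over a complex curve, with generic fibre of general type. Unless it is birationally isotrivial, the union of its sections is not Zariski dense.
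\end{conj}

Mourougane~\cite{mourougane} proved this for general members of a linear system $|\lambda\boxtimes\oc(d)|$ on $B\times\pb^{n+1}$, when $d$ is large enough and the family is \emph{moving enough}, which mainly requires $\deg\lambda$ to be large. We prove that there are in fact no sections, and we do so in the following range of degrees:
\begin{equation}\tag{$*$}\label{range}
n\geq 2\ \text{ and }\ d\geq n+4,\qquad\text{or}\qquad n\geq 100\ \text{ and }\ d=n+3.
\end{equation}

\begin{main}
Assume \eqref{range}. There is an integer $k=k(n,d)$ with the following property. For every smooth projective complex curve $B$ of genus $g$ and every line bundle $\lambda$ on $B$ of degree at least $2g+k$, the families in a non-empty Zariski open subset of $|\lambda\boxtimes\oc_{\pb^{n+1}}(d)|$ have no section.
\end{main}

The fibres are of general type exactly when $d\geq n+3$. So the theorem covers the whole range of Lang's conjecture for $n\geq100$. For $2\leq n\leq99$ it misses the single degree $d=n+3$, which we have not been able to treat. For $d\leq n+1$ every family has a section by Tsen's theorem, and for $h^0(\lambda)\leq n+1$ every family has a constant section.

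The point of the statement is the Zariski open set. That \emph{very general} families have no section is classical and follows from one diagonal example, recalled in Section~\ref{sec:none}; see~\cite{ghms} for a general theory. The families with a section form a countable union of closed sets, and we have to show that this union is not dense.

Lang's conjecture is known when the cotangent bundle is ample~\cite{noguchi} and for varieties finite over abelian varieties; see the survey~\cite{xie}. Vojta's conjecture, which implies it, is the subject of the very recent preprints~\cite{oai,peng}. We do not use them. Vojta's inequality holds outside an unspecified closed subset, and here that subset has to be determined. For a fixed very general hypersurface, the corresponding problem was studied by Clemens~\cite{clemens}, Ein~\cite{ein}, Voisin~\cite{voisin} and Abe~\cite{abe}. Coskun and Riedl~\cite{cr} showed that the exceptional set is swept out by lines when $d\geq(3n+5)/2$.

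The main theorem is deduced from a height inequality. Put $\kappa=d-n-2$ and $Y=|\oc_{\pb^{n+1}}(d)|$. A family is a map $F:B\to Y$. Its generic fibre is a hypersurface $X$ over $K=\cb(B)$, and a section is a point $x\in X(K)$, of height $h(x)=\deg x^*\oc(1)$. Given a non-constant $t\in K$, the derivatives of $F$ with respect to $t$ define a $K$-point $j_kF$ of the space $J_kY$ of $k$-jets of curves in $Y$.

\begin{thm}\label{theo1}
Assume \eqref{range}. There are an integer $k$, a proper closed subset $\Theta\subset J_kY$ and a constant $C$, depending only on $n$ and $d$, with the following property. If $j_kF\notin\Theta$, then every $x\in X(K)$ with
$$h(x)>C(\deg F+g+\deg t)$$
lies on a geometrically integral curve $\Gamma\subset X$ defined over $K$, of geometric genus $0$ and degree at most $(n-3)/\kappa$, which has a $K$-point of height at most $h(x)/2$.
\end{thm}

The proof studies the bundles of forms vanishing at $x$, as in~\cite{ein,voisin}. In the first part (Sections~\ref{sec:jets} to~\ref{sec:lower}) we use jet differentials to show that these bundles have very negative quotients. In the second part (Section~\ref{sec:curves}) we use Castelnuovo theory to show that so much negativity must come from a rational curve. A related comparison of two height bounds, for entire curves and in degree about $2n$, is made in~\cite{ghx}. The main theorem is derived in Section~\ref{sec:none}. The argument is by contradiction and does not compute $k$, $\Theta$ or $C$.

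\section{Jet spaces and slopes}\label{sec:jets}

Let $\pb^{n+1}$ be the space of lines in $V=\cb^{n+2}$, and put $S_j=\Sym^jV^*$.

\subsection{Passing to the limit}
\emph{Until the end of Section~\ref{sec:curves} we assume that Theorem~\ref{theo1} is false.}
The triples $(k,\Theta,C)$ form a directed set: one increases $k$ and $C$ and enlarges the inverse image of $\Theta$. Choose a counterexample $(B,t,F,x)$ for each triple, and an ultrafilter containing the final segments of this set. We omit the index from the notation. Assertions are meant for almost all indices, and limits are taken along the ultrafilter.

The height $h=h(x)$ tends to infinity, while $\deg F$, $g$ and $\deg t$ are $o(h)$. Let $\kb\supset\cb$ be the ultraproduct of the fields $K$. For every $k$, the point $j_kF\in J_kY(\kb)$ lies over the generic point of the complex variety $J_kY$.

\subsection{Slopes}
A \emph{bundle} is a vector bundle on $B$ whose rank does not depend on the index and whose Harder--Narasimhan slopes are $O(h)$. \emph{From now on, degrees of bundles, slopes and heights are divided by $h$ and replaced by their limits.} Thus $L=x^*\oc(1)$ has degree $1$, while $\lambda=F^*\oc_Y(1)$ and $\Omega_B$ have degree $0$.

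A bundle $E$ has $\rk E$ slopes, counted with multiplicity. Let $E^{\geq\sigma}$ be the step of the Harder--Narasimhan filtration formed by the slopes $\geq\sigma$. The generic fibres of $E$ define a $\kb$-vector space, again denoted by $E$. The slope of a non-zero vector is the largest $\sigma$ for which it lies in $E^{\geq\sigma}$. A basis is \emph{adapted} to a filtration if each step is spanned by a part of it. We use the following standard facts, which also hold after extending the field of constants.

\begin{enumerate}
\item[(a)] The filtration is compatible with morphisms, duals and tensor operations. In particular, if $\lc$ is a line bundle, a global section of $\Sym^pE\otimes\lc$, written in an adapted basis, only involves monomials of total slope $\geq-\deg\lc$.
\item[(b)] Since $g=o(h)$, the bundle $E^{\geq\sigma}$ is generated by maps from a line bundle of degree $\sigma$. Hence $E$ has a complete flag of subbundles, refining its filtration, whose successive quotients have the slopes of $E$ as degrees.
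\item[(c)] For $s>0$ put $\Phi(E,s)=\sum(-\sigma-s)_+$, where $\sigma$ runs over the slopes and $u_+=\max(u,0)$. For any point $b\in B$,
$$\Phi(E,s)=\max_{Q}\,(-\deg Q-s\rk Q)=\lim\frac1h\,h^1\big(B,E(\lfloor sh\rfloor b)\big),$$
where $Q$ runs over the quotient bundles of $E$. So $\Phi$ is subadditive in exact sequences and does not increase on passing to a quotient.
\end{enumerate}

Let $M_j$ be the kernel of the evaluation $S_j\otimes\oc_B\to L^j$, and put $\Phi_j(s)=\Phi(M_j,s)$. We write the slopes of $M_1$ as $-\mu_i$, with
$$\mu_1\geq\dots\geq\mu_{n+1}\geq0,\qquad\sum\mu_i=1.$$
We define $s_0\in(0,1]$ by the equation
\begin{equation}\label{s0}
\sum_i\min(2\mu_i,s_0)=1.
\end{equation}

\subsection{Jets of a lifting}\label{lifting}
Let $Z\to Y$ be a surjective morphism from a fixed complex projective manifold of dimension $r$. Let $f:B\to Z$ be a lifting of $F$ of degree $O(h)$, and put $\Omega=f^*\Omega_Z$.

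Let $\cj_k\to B$ be the space of $k$-jets of maps from $B$ to $Z$. The conormal bundle of its section $j_kf$ is $\cd_k\Omega$, where $\cd_kE$ denotes the dual of the bundle of principal parts of order $k$ of $E^*$. The functor $\cd_k$ is exact, and the filtration $\cd_0E\subset\dots\subset\cd_kE$ by the \emph{order} has quotients $E\otimes T_B^{j}$. Hence $(\cd_kE)^{\geq\sigma}=\cd_k(E^{\geq\sigma})$.

The function $t$ identifies the generic fibre of $\cj_k$ with $J_kZ\otimes K$. So $f$ gives a point $z\in J_kZ(\kb)$, with cotangent space $\cd_k\Omega$. Put
$$\cn_k=\ker\big(\cd_k\Omega\to\Omega_{\kb/\cb}\big),\qquad\cn_j=\cn_k\cap\cd_j\Omega\quad(j\leq k).$$
Thus $\cn_k$ is the conormal space at $z$ of the smallest complex subvariety containing~$z$.

\begin{lem}\label{dominant}
If the image of a subspace $\Omega'\subset\Omega$ in $f^*\Omega_{Z/Y}$ has dimension $c$, then $\dim(\cn_j\cap\cd_j\Omega')\leq(j+1)c$.
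\end{lem}
\begin{proof}
As $j_jF$ is generic, the space $\cd_jF^*\Omega_Y$ injects into $\Omega_{\kb/\cb}$, so it meets $\cn_j$ trivially. Hence $\cn_j$ injects into $\cd_jf^*\Omega_{Z/Y}$. There the image of $\cd_j\Omega'$ has dimension $(j+1)c$.
\end{proof}

Étale coordinates $z_1,\dots,z_r$ on $Z$ give coordinates $z_i^{(j)}$ on $J_kZ$. Let $E_{k,m}$ be the vector bundle on $Z$ of polynomials in the $z_i^{(j)}$, $1\leq j\leq k$, of weighted degree at most $m$, where $z_i^{(j)}$ has degree $j$. A section of $E_{k,m}\otimes\lc$ defines a section of $\lc$ on $\cj_k$, with poles bounded by $2m$ times the divisor of zeros of $dt$. That divisor has degree $0$ in our convention.

\section{Schwarz lemma and Morse inequalities with multiplicities}

We keep the notation of \S\ref{lifting} and put $e=\dim Z-\dim Y$. A decreasing filtration $\Omega^\sigma$ of $\Omega$ induces one on the quotient $f^*\Omega_{Z/Y}$. We write its jumps, with multiplicities, as $\nu_1\geq\dots\geq\nu_e$. This section proves the following.

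\begin{prop}\label{canonical}
\begin{enumerate}
\item[(i)] Take $\Omega^\sigma=\Omega^{\geq\sigma}$. For every positive $\nu\geq\nu_1$,
$$\deg f^*K_Z\leq\sum_{i=1}^e\max(\nu_i,\nu/2).$$
\item[(ii)] Let $\cc$ be a bundle, and let $\varphi$ be a morphism to $Z$ from a Zariski neighbourhood of the zero section of $\cc$. Assume that $\varphi$ restricts to $f$ and that $d\varphi:\cc\to f^*T_Z$ is surjective. Take $\Omega^\sigma=\Omega\cap(\cc^*)^{\geq\sigma}$. Then
$$\deg f^*K_Z\leq\sum_{i=1}^e\max(\nu_i,0).$$
\end{enumerate}
\end{prop}

Fix $w_0\in(\nu/2,\nu]$ in case (i), and $w_0=0$ in case (ii). Put $\Sigma=\sum\max(\nu_i,w_0)$. It is enough to prove that $\deg f^*K_Z\leq\Sigma$.

Choose a basis $(\omega_a)$ of $\cn_k$ adapted both to the $\cn_j$ and to the $\cn_k\cap\cd_k\Omega^\sigma$. Each $\omega_a$ has an order $j_a$, and a slope $\sigma_a$, computed in $\cd_k\Omega$ in case (i) and in $\cd_k\cc^*$ in case (ii). Give it the \emph{weight} $w_a=\max(\sigma_a,w_0)$. Applying Lemma~\ref{dominant} to $\Omega$ and to each $\Omega^\sigma$, we get
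\begin{equation}\label{weights}
\sigma_a\leq\nu_1,\qquad\sum_{j_a\leq j}w_a\leq(j+1)\Sigma.
\end{equation}

\subsection{Schwarz lemma}
A negatively twisted jet differential vanishes at $z$, and we need its order of vanishing. The idea of differentiating it in the directions of the parameters comes from~\cite{ekl} and from Siu's slanted vector fields~\cite{siu}.

\begin{lem}\label{schwarz}
There are formal functions $\xi_a$ on $J_kZ\otimes\kb$ at $z$, with $\xi_a(z)=0$ and $d\xi_a=\omega_a$, such that, for every line bundle $\lc$ on $Z$, every $P\in H^0(Z,E_{k,m}\otimes\lc)$ lies in the ideal generated by the monomials $\xi^\alpha$ with $\sum\alpha_aw_a\geq-\deg f^*\lc$.
\end{lem}
\begin{proof}
Let $\gamma(\xi)\in J_kZ(\kb[[\xi]])$ be a formal slice through $z$ whose tangent vectors are dual to the $\omega_a$. Choose a transcendence basis $(y_i)$ of $\cb(z)$ over $\cb$, and extend the $\partial/\partial y_i$ to commuting derivations $\partial_i$ of $\kb$. They give a homomorphism of $\cb$-algebras
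$$\mathsf T=\exp\Big(\sum\zeta_i\partial_i\Big):\kb\to\kb[[\zeta]].$$
The vectors $\partial_iz$ form a basis of the orthogonal of $\cn_k$. So the point $\mathsf T\gamma\in J_kZ(\kb[[\zeta,\xi]])$ defines formal coordinates $(\zeta,\xi)$ at $z$, with $d\xi_a=\omega_a$.

Trivialise $\lc$ near $z$, over $\cb$, and write $P(\gamma(\xi))=\sum c_\alpha\xi^\alpha$. As $P$ is defined over $\cb$, its expansion in these coordinates is
\begin{equation}\label{expansion}
P=\sum\mathsf T(c_\alpha)\,\xi^\alpha.
\end{equation}
It remains to see that, for a suitable slice, $c_\alpha\neq0$ implies $\sum\alpha_aw_a\geq-\deg f^*\lc$.

\emph{Case} (i). Any slice will do. Give a vector of slope $\sigma$ in $\cd_k\Omega$ the weight $\min(\max(\sigma,w_0),\nu)$. By \eqref{weights}, this gives $w_a$ for $\omega_a$. Consider local fibre coordinates on $\cj_k$ which vanish on the section $j_kf$ and whose differentials are adapted to the filtration by weights. Two such systems differ by a filtered linear map and by non-linear terms, and the latter have weight at least $2w_0>\nu$. So the part of lowest weight of $P$ does not depend on the coordinates. It is a global section of $\Sym(\gr\cd_k\Omega)\otimes f^*\lc$, up to a twist of degree $0$.

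By \eqref{expansion}, this section is the sum of the non-zero terms $c_\alpha\omega^\alpha$ of least weight. The $\omega_a$ are part of a basis adapted to the slopes. By (a), these terms satisfy $\sum\alpha_a\sigma_a\geq-\deg f^*\lc$, and we conclude because $w_a\geq\sigma_a$.

\emph{Case} (ii). Complete $(\omega_a)$ to an adapted basis of $\cd_k\cc^*$, and let $v_a$ be the corresponding vectors of the dual basis. The map $\varphi$ induces a map $\varphi_k$ to $\cj_k$ from a neighbourhood of the zero section of $(\cd_k\cc^*)^*$, the bundle of $k$-jets of sections of $\cc$. Take $\gamma(\xi)=\varphi_k(\sum\xi_av_a)$. Every line bundle on an open subset of $\cc$ comes from $B$, so $\varphi^*\lc$ is the pull-back of $f^*\lc$. Each homogeneous part of $P\circ\varphi_k$ is therefore a global section of $\Sym(\cd_k\cc^*)\otimes f^*\lc$, up to a twist of degree $0$. We conclude again by (a).
\end{proof}

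\subsection{Morse inequalities}
We now construct jet differentials which do not vanish too much at $z$. Their existence is Demailly's theorem~\cite{demailly}. We follow his probabilistic argument, in an algebraic form close to that of Cadorel~\cite{cadorel}, and keep track of the Taylor expansion. Let $A$ be ample on $Z$, and put $\Lambda_k=1+\frac12+\dots+\frac1k$.

\begin{lem}\label{morse}
Given $\bar w>0$, there is a constant $C_1$ such that the following holds for every rational $\ep\in(0,1)$ and all large $k$. Let $(\omega_{j,i})_{0\leq j\leq k,\,1\leq i\leq r}$ be a basis of $\cd_k\Omega$ with $\omega_{j,i}\in\cd_j\Omega$, and give $\omega_{j,i}$ a weight $w_{j,i}\in[0,\bar w]$. Then there are $m,q>0$ and a non-zero
$$P\in H^0(Z,E_{k,m}\otimes A^{\ep q}\otimes K_Z^{-q})\otimes\kb$$
whose homogeneous part of lowest degree at $z$ contains a monomial in the $\omega_{j,i}$ of weight at most
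$$q\Big(\frac1{\Lambda_k}\sum_{j\geq1,\,i}\frac{w_{j,i}}j+C_1\ep\Big).$$
\end{lem}
\begin{proof}
Put $p=kr+1$, $q=m\Lambda_k/p$ and $\lc=A^{\ep q}\otimes K_Z^{-q}$, with $m$ sufficiently divisible. In this proof $\ep$ is fixed, and $o(\cdot)$ refers to $k\to\infty$ with $m\gg k$.

\emph{Typical exponents.} Let $\ca$ be the set of exponents $\alpha=(\alpha_{j,i})_{j\geq1}$ with $\sum j\alpha_{j,i}\leq m$, endowed with the uniform probability. As $m\to\infty$, the vector $(j\alpha_{j,i}/m)$ becomes uniformly distributed in a simplex. In the limit its coordinates have mean $1/p$ and $L^b$ norm at most $b/p$, and its covariance matrix is at most $p^{-2}$ times the identity. So a linear form $\sum c_{j,i}\alpha_{j,i}$ with bounded coefficients has mean asymptotic to $q\Lambda_k^{-1}\sum c_{j,i}/j$, standard deviation $O(q/\Lambda_k)$, and $L^b$ norm $O_b(q)$.

Put $\alpha_i=\sum_j\alpha_{j,i}$. Call $\alpha$ \emph{typical} if
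$$|\alpha_i-q|\leq\ep q\ \text{ for all }i,\qquad\Big|\sum w_{j,i}\alpha_{j,i}-\frac q{\Lambda_k}\sum\frac{w_{j,i}}j\Big|\leq\ep q.$$
The inequalities of Chebyshev and Cauchy--Schwarz give
\begin{equation}\label{typical}
\sum_{\alpha\text{ not typical}}(q+|\alpha|)^r+\sum_{\alpha\in\ca}\sum_i|\alpha_i-q|\,(q+|\alpha|)^{r-1}=o(|\ca|q^r).
\end{equation}

\emph{Counting sections.} Choose étale coordinates $z_i$ near the image $z_0$ of $z$ in $Z$. Choose a smooth projective modification $Z'\to Z$, isomorphic near $z_0$, on which the flag defined by the $dz_i$ extends to a filtration of the pull-back of $\Omega_Z$ with line bundle quotients $L_i$. Order the monomials in the $z_i^{(j)}$ by their degree in the variables of order $k$, then of order $k-1$, and so on, and break ties lexicographically according to the flag. This refines the filtration of Green and Griffiths~\cite{gg}, and it filters the pull-back of $E_{k,m}\otimes\lc$ with quotients
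$$L_\alpha=A^{\ep q}\otimes\bigotimes_iL_i^{\alpha_i-q},\qquad\alpha\in\ca.$$
Write each $L_i$ as a difference of very ample divisors. The restriction sequences give $h^0(L_\alpha)=O((q+|\alpha|)^r)$, and show that $(h^0-h^1)(L_\alpha)$ differs from $(h^0-h^1)(A^{\ep q})$ by $O(\sum_i|\alpha_i-q|(q+|\alpha|)^{r-1})$. As $A$ is nef and big on $Z'$, we obtain from \eqref{typical}
$$h^0(Z,E_{k,m}\otimes\lc)\geq\sum_\alpha(h^0-h^1)(L_\alpha)\geq\Big(\frac{\ep^rA^r}{r!}-o(1)\Big)|\ca|q^r.$$

\emph{Bounding the multiplicity.} Extend the scalars to $\kb$. Suppose that the highest monomial of a section $P$ has a typical exponent $\alpha$, with coefficient $c_\alpha\in H^0(L_\alpha)$. The degree of $L_\alpha$ in a fixed embedding of $Z'$ is $O(\ep q)$, hence so is the multiplicity of $c_\alpha$ at $z_0$. Moreover $\partial^\alpha P=\alpha!\,c_\alpha$. So $P$ has multiplicity at most $(r+C_2\ep)q$ at $z$, with $C_2$ independent of $\ep$ and $k$. By \eqref{typical}, the sections of larger multiplicity form a subspace of dimension $o(|\ca|q^r)$.

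\emph{Choosing the monomial.} Take as coordinates at $z$ the affine combinations of the $z_i^{(j)}$ which vanish at $z$ and have differentials $\omega_{j,i}$. This change is triangular with respect to the order. So all the exponents occurring in a section have the form $(\alpha^0,\alpha)$, where $\alpha^0$ concerns the $r$ variables of order $0$ and $\alpha\in\ca$. Fix a total order on these exponents refining the total degree. By the last two steps, at least $(\ep^rA^r/r!-o(1))|\ca|q^r$ exponents of total degree at most $(r+C_2\ep)q$ occur as the least exponent of a section. Only $o(|\ca|q^r)$ of them have $\alpha$ not typical. Choose one with $\alpha$ typical. Then $|\alpha|\geq r(1-\ep)q$, so $|\alpha^0|\leq(r+C_2)\ep q$, and its weight is as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{canonical}]
Complete $(\omega_a)$ to a basis of $\cd_k\Omega$ adapted to the order, and give weight $0$ to the new vectors. By \eqref{weights} the weights are bounded independently of $k$, and summation by parts gives $\sum_{j\geq1}w_{j,i}/j\leq(\Lambda_k+1)\Sigma$. The section given by Lemma~\ref{morse} lies in the ideal of Lemma~\ref{schwarz}. Comparing weights,
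$$\deg f^*K_Z-\ep\deg f^*A\leq(1+\Lambda_k^{-1})\Sigma+C_1\ep.$$
Let $k\to\infty$, and then $\ep\to0$.
\end{proof}

\section{Negativity from the universal family}\label{sec:lower}

Let $\cu\subset Y\times\pb^{n+1}$ be the universal hypersurface. By adjunction, $K_\cu$ has degree $\kappa$ on $(F,x)$. We derive two lower bounds for the functions $\Phi_j$.

\subsection{Using a flag}
\begin{prop}\label{flag}
For every $s>0$,
$$\Phi_d(s)\geq\kappa-ns+\sum_{i<j}(\mu_i-\mu_j-s)_+.$$
\end{prop}
\begin{proof}
Let $Z\to\cu$ be the bundle of complete flags in the space of linear forms vanishing at the point. A flag $\mathcal F$ of $M_1$ as in (b) gives a lifting $f=(F,x,\mathcal F)$, with
$$\deg f^*K_Z=\kappa+\sum_{i<j}(\mu_i-\mu_j).$$
Apply Proposition~\ref{canonical}(ii) with
$$\cc=(\End V\otimes\oc_B)\oplus(M_d\otimes\lambda)\oplus\End M_1,$$
$$\varphi(U,G,U')=(1+U)\cdot\big(F+G,\,x,\,(1+U')\mathcal F\big).$$
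Since $GL(V)$ is transitive on flags, $d\varphi$ is already surjective on the first two summands. We get $\deg f^*K_Z\leq\int_0^\infty c(\sigma)\,d\sigma$, where $c(\sigma)$ is the dimension of the image of $\Omega^\sigma$ in $f^*\Omega_{Z/Y}$.

Let $\sigma>0$. A covector in $\Omega^\sigma$ kills all vectors of $\cc$ of slope $>-\sigma$. In particular it kills $\End V$, so it is determined by its restriction to $M_d\otimes\lambda$. Hence $c(\sigma)\leq\rk(M_d^*)^{\geq\sigma}$, and $\int_s^\infty c\leq\Phi_d(s)$.

The vectors of slope $>-\sigma$ in $\End M_1$ give one independent vertical direction for each pair $i<j$ with $\mu_i-\mu_j<\sigma$. Hence also $c(\sigma)\leq n+\#\{i<j:\mu_i-\mu_j\geq\sigma\}$, and $\int_0^sc\leq ns+\sum_{i<j}\min(\mu_i-\mu_j,s)$. Adding the two integrals gives the result.
\end{proof}

\subsection{Using the partial derivatives}
Take now $Z=\cu$ and $f=(F,x)$, and let $\nu_1\geq\dots\geq\nu_n$ be the jumps of Proposition~\ref{canonical}(i). Put
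$$\psi_s(\nu)=(\nu-s)\big(1+\#\{i:\mu_i\geq\nu\}\big)+\sum_{\mu_i<\nu}\mu_i.$$

\begin{prop}\label{partials}
For every $s>0$ and every set $I$ of indices $j$ with $\nu_j>0$,
$$\Phi_{d-1}(s)\geq\sum_{j\in I}\psi_s(\nu_j).$$
\end{prop}
\begin{proof}
By (b), there are a sum $N$ of line bundles of degrees $-\nu_j$, $j\in I$, and a map $u:f^*T_\cu\to N$ which is generically surjective on the vertical tangent vectors. We ignore twists by $\lambda$, and write tangent vectors as pairs $(G,v)\in S_d\oplus V$ with $G(x)+\partial_vF(x)=0$.

As $N$ is negative, $u$ kills the vector fields coming from $\End V=S_1\otimes V$. The field attached to $l\otimes v$ is $(-l\,\partial_vF,\ l(x)v)$. Therefore
\begin{equation}\label{jacobian}
u(l\,\partial_vF,0)=l(x)\,u(0,v)\qquad\text{when }\partial_vF(x)=0.
\end{equation}
Let $Q$ be the image of the map
$$M_{d-1}\to N\otimes V,\qquad P\mapsto\big(l\mapsto u(lP,0)\big),$$
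and consider the exact sequence $0\to N\otimes L^{-1}\to N\otimes V\to N\otimes M_1^*\to0$. By \eqref{jacobian}, $Q$ meets $N\otimes L^{-1}$ in a subsheaf of full rank. The map $M_{d-1}\to N\otimes M_1^*$ extends to $S_{d-1}\otimes\oc_B$ by the same formula, so its image lies in $(N\otimes M_1^*)^{\geq0}$. Hence
$$\deg Q+s\rk Q\leq\sum_{j\in I}\Big(s-\nu_j-1+\sum_{\mu_i\geq\nu_j}(\mu_i-\nu_j+s)\Big)=-\sum_{j\in I}\psi_s(\nu_j),$$
and we conclude by (c).
\end{proof}

\section{Construction of rational curves}\label{sec:curves}

\subsection{Curves of small degree}
\begin{lem}\label{small}
Let $n\geq2$ and $\kappa\geq1$. Over an algebraically closed extension of $\cb$, let $\Gamma$ be an integral curve of degree $\delta<2a$ spanning a $\pb^a$. If $\Gamma$ lies on a hypersurface outside a fixed proper closed subset of $Y$, then it is rational and $\kappa\delta\leq n-3$.
\end{lem}
\begin{proof}
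By Castelnuovo's estimate~\cite[III.2]{acgh}, the number of conditions imposed by $\Gamma$ on $S_d$ is at least
$$\sum_{j=0}^d\min\big(\delta,j(a-1)+1\big)=1+a+(d-1)\delta.$$
Let $p$ be its geometric genus. By Clifford's theorem, $\oc(1)$ is non-special on the normalisation, so it has $\delta+1-p$ sections. There are finitely many triples $(a,\delta,p)$, and for each we compare dimensions.

For $p\geq1$ the curves depend on at most $(n+2)(\delta+1-p)+4p-4\leq(d-1)\delta$ parameters, which is too few. For $p=0$ they depend on at most $(a+1)(n+2+\delta-a)-4$ parameters. This is enough only if
$$\kappa\delta\leq n-3-(\delta-a)(n-a).$$
If $a=n+1$ this gives $a\leq n-3$, which is absurd. So $a\leq n$ and $\kappa\delta\leq n-3$.
\end{proof}

\subsection{The generic hyperplane section}
Let $A$ now denote a very ample line bundle on $B$ of ordinary degree $2g+1$; its degree is $0$ in our convention. Let $(e_\alpha)$ be a basis of $H^0(B,A)\otimes S_1$. Put $l_0=\sum u_\alpha e_\alpha$, where the $u_\alpha$ are indeterminates, and work over $\fb=\cb((u_\alpha)_\alpha)$, the field of rational functions in them.

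The divisor $D$ of $l_0(x)$ is a single closed point of $B_\fb$, lying over the generic point of $B$. Its residue field $\eb$ has degree $h+2g+1$ over $\fb$, so $\deg D=1$. It is the generic hyperplane section of a projective embedding of $B$. Its Galois group is therefore the full symmetric group~\cite[III.1]{acgh}, and there is no field strictly between $\fb$ and $\eb$.

Put
$$M_j'=\ker\big(S_j\otimes\oc\to L^j|_D\big),\qquad\ch_j(s)=1-\Phi(M_j',s).$$
The function $\ch_j$ is concave, non-decreasing and piecewise linear with integer derivatives. It goes from $0$ to $1$. The exact sequences
$$0\to M_{j-1}\otimes A^{-1}\xrightarrow{\ l_0\ }M_j\to M_j'/l_0S_{j-1}\to0,\qquad 0\to M_1\to M_1'\to A^{-1}\to0$$
give
\begin{equation}\label{layers}
\Phi_j(s)\leq\sum_{i=1}^j\big(1-\ch_i(s)\big),\qquad\ch_1(s)=1-\Phi_1(s)=\sum_i\min(\mu_i,s).
\end{equation}

By (c), $\ch_j(s)$ is the normalised dimension of the subspace of $\eb$ formed by the values at $D$ of $S_j\otimes H^0(\oc(\lfloor sh\rfloor b))$. In particular it is non-decreasing in $j$. In a finite separable extension $\eb/\fb$ without intermediate fields, non-zero subspaces satisfy
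$$\dim UU'\geq\min\big([\eb:\fb],\ \dim U+\dim U'-1\big),$$
by the linear Kneser theorem of~\cite{hlx}. This gives Castelnuovo's inequality
\begin{equation}\label{kneser}
\ch_{i+j}(s+s')\geq\min\big(1,\ \ch_i(s)+\ch_j(s')\big).
\end{equation}

Call a quotient bundle $\rc$ of $S_j\otimes\oc$ \emph{admissible} if the evaluation at $D$ factors through it. The kernel of $\rc\to L^j|_D$ is then a quotient of $M_j'$, so (c) gives
\begin{equation}\label{admissible}
\ch_j(s)\leq\deg\rc+s\rk\rc.
\end{equation}
Suppose that $\ch_j(s)<1$, and put
$$I_j=(M_j')^{\geq-s},\qquad Q_j=M_j'/I_j\neq0,\qquad\rc_j=(S_j\otimes\oc)/I_j.$$
The sheaf $\rc_j$ has no torsion. Otherwise its torsion would map isomorphically onto the simple module $L^j|_D$, and the negative bundle $Q_j$ would be a quotient of $S_j\otimes\oc$. So $\rc_j$ is admissible. It achieves equality in \eqref{admissible}, and its rank is the right derivative of $\ch_j$ at $s$. By (a), $S_1I_j\subset I_{j+1}$.

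\subsection{Slow growth gives a rational curve}
\begin{prop}\label{growth}
Let $j\geq1$ and $\sigma\geq\min(s_0/4,1/6)$. If $\ch_j(\sigma)+\ch_{j+1}(\sigma)<1$, then
$$\ch_{j+1}(\sigma)-\ch_j(\sigma)\geq\min(\sigma,1/d).$$
\end{prop}
\begin{proof}
Put $\ep=\ch_{j+1}-\ch_j\geq0$, and suppose that $\ep(\sigma)<\min(\sigma,1/d)$. We show that $x$ then satisfies the conclusion of Theorem~\ref{theo1}, contrary to its choice.

\emph{Step 1: two quotients of the same rank.}
Let $s\geq\sigma$ be the first point where the right derivative of $\ep$ is non-negative, and put $\eta=\ep(s)$. As the derivatives are integers, $\eta+s-\sigma\leq\ep(\sigma)<\sigma$. So $s<2\sigma$, and $\ch_j(s)\leq2\ch_j(\sigma)<1$. Hence $\ch_j$ has a positive right derivative at $s$, and so has $\ch_{j+1}$. The bundles $\rc_j$ and $\rc_{j+1}$ are thus defined at $s$, and $\rk\rc_{j+1}\geq\rk\rc_j$.

Fix $l\in S_1$ with $l(x)\neq0$. The image $l\rc_j\subset\rc_{j+1}$ is an admissible quotient of $S_j\otimes\oc$. Its degree is at most $\deg\rc_{j+1}$, because the cokernel is globally generated. By \eqref{admissible},
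$$\eta\geq s\,(\rk\rc_{j+1}-\rk l\rc_j).$$
As $\eta<s$, the map $l:\rc_j\to\rc_{j+1}$ is generically an isomorphism. The divisor $\Delta$ of its determinant has degree $\eta<1$, so it does not contain $D$. By concavity, $\sigma\rk\rc_j\leq\ch_j(\sigma)$. Every integer $\delta\leq\rk\rc_j$ therefore satisfies
\begin{equation}\label{bezout}
(2\delta+1)\eta\leq2\delta\sigma+\eta\leq\ch_j(\sigma)+\ch_{j+1}(\sigma)<1.
\end{equation}

\emph{Step 2: a multisection.}
For $l'\in S_1$ put $T_{l'}=l^{-1}l':\rc_j\to\rc_j(\Delta)$. The map
$$l\,[T_{l'},T_{l''}]=l'T_{l''}-l''T_{l'}:\ \rc_j\to\rc_{j+1}(\Delta)$$
becomes zero after evaluation at $D$, so it takes its values in $Q_{j+1}(\Delta)$. The slopes of this bundle are less than $\eta-s<0$, while $\rc_j$ is globally generated. Hence the $T_{l'}$ commute.

It follows that the form $l'\mapsto\det(l':\rc_j\to\rc_{j+1})$ splits into linear factors over an algebraic closure of $\fb(B)$. It is thus the Chow form of a zero-cycle of $\pb^{n+1}$ over $\fb(B)$, of degree $\rk\rc_j$. Its coefficients are sections of $\oc(\Delta)$, so the cycle has height at most $\eta$. At $D$ the form is non-zero, and it vanishes on all the $l'$ which vanish at $x(D)$. So the closure of the cycle passes through $x(D)$.

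We get an integral curve $\cz\subset(B\times\pb^{n+1})_\fb$ through $x(D)$, of some degree $\delta\leq\rk\rc_j$ over $B$, on which $\oc(1)$ has degree at most $\eta$. A section of a line bundle of degree $<1$ on $\cz$ which vanishes at $x(D)$ is zero. As $d\eta<1$, both $F$ and $l_0$ vanish on $\cz$.

\emph{Step 3: lifting the multisection.}
We differentiate with respect to the hyperplane, as in the proofs of Laudal's lemma~\cite{laudal,green}. Let $z$ be the generic point of $\cz$. For general $l'\in S_1$, the function $w=l'(z)/l(z)$ generates $\fb(\cz)$ over $\fb(B)$. It maps $\cz$ birationally to a curve $\cz_1\subset(B\times\pb^1)_\fb$. The equation of $\cz_1$ is a form $G$ of degree $\delta$ in $l,l'$, with coefficients in a line bundle of degree at most $\eta$. That line bundle is defined over $\cb$, since $\fb$ is purely transcendental. So we may apply $\partial_\alpha=\partial/\partial u_\alpha$ to $G$.

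Write $G(x)=l_0(x)\chi$. Then $(\partial_\alpha G)(x)=e_\alpha(x)\chi$ at $D$. So the form
$$e_\beta\,\partial_\alpha G-e_\alpha\,\partial_\beta G$$
vanishes at $x(D)$. Its degree on $\cz$ is at most $(2\delta+1)\eta<1$, so it vanishes on $\cz$. Extend the $K$-derivations $\partial_\alpha$ to $\fb(\cz)$ and differentiate $G(1,w)=0$. We obtain
$$e_\beta(z)\,\partial_\alpha w=e_\alpha(z)\,\partial_\beta w.$$
So the differentials over $K$ of all the affine coordinates of $z$ are proportional, and $K(z)$ has transcendence degree at most $1$ over $K$. It is not algebraic over $K$, because $l_0(z)=0$. Hence $z$ maps to the generic point of an integral curve $\Gamma\subset X$ over $K$.

Let $\cs\subset B\times\pb^{n+1}$ be the closure of $\Gamma$. It contains $x(B)$. The divisor of $l_0$ on $\cs_\fb$ is the generic member of a base point free system, so it is integral and equals $\cz$. In particular $\deg\Gamma=\delta$.

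The form $\partial G/\partial l'$ does not vanish on $\cz$, so by \eqref{bezout} it does not vanish at $x(D)$. Thus $\cz_1$ is regular at the image of $x(D)$. Then $\cz$ is regular at $x(D)$, and so is $\cs_\fb$, on which $\cz$ is a Cartier divisor. Therefore $x$ is a smooth $K$-point of $\Gamma$, and $\Gamma$ is geometrically integral.

\emph{Step 4: the curve is rational.}
Let $\Gamma$ span a $\pb^a$, and suppose that $\delta\geq2a$. The $\delta$ conjugates of $z$ lie in a hyperplane of $\pb^a$, and each has height at most $\eta/\delta$. Their span defines an admissible quotient of $S_1\otimes\oc$ of rank at most $a$ and degree at most $a\eta/\delta\leq\eta/2$. By \eqref{admissible} and \eqref{bezout},
$$\ch_1(2\sigma)\leq\delta\sigma+\eta/2<1/2=\ch_1(s_0/2).$$
So $\sigma<s_0/4$, and hence $\sigma\geq1/6$. Then \eqref{bezout} gives $\delta\leq2$. But lines and conics have $\delta=a$. This contradiction shows that $\delta<2a$. By Lemma~\ref{small}, $\Gamma$ has genus $0$ and $\kappa\delta\leq n-3$.

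\emph{Step 5: a smaller point.}
Let $\tilde\cs$ be a resolution of $\cs$, let $H$ be the pull-back of $\oc(1)$, and let $\omega$ be the relative canonical class over $B$. We have $0\leq H^2\leq\eta$. The divisor of $l_0$ on $\tilde\cs_\fb$ is the normalisation of $\cz_1$. Adjunction on $\tilde\cs$ and on $B\times\pb^1$ gives $H^2+\omega\cdot H\leq2(\delta-1)\eta$. Hence
$$\beta:=\frac{H^2}\delta+\frac{\omega\cdot H}2\leq\delta\eta<\frac12.$$
The $(-1)$-curves of a reducible fibre have total multiplicity at least $2$, so one of them has $H$-degree $c\leq\delta/2$. Contract it, and replace $H$ by its direct image, which is nef. Before division by $h$, this changes $\beta$ by $c^2/\delta-c/2\leq0$.

Repeating, we reach a ruled surface. There $H\equiv-\frac\delta2\omega+\beta\cdot(\text{fibre})$, with the new value of $\beta$. By Nagata's theorem~\cite{nagata}, a ruled surface has a section of self-intersection at most $g$. As $g=o(h)$, this section has $H$-degree at most $\beta$, and so has its strict transform on $\tilde\cs$. This is a $K$-point of $\Gamma$ of height less than $1/2$.
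\end{proof}

We can now bound the $\Phi_j$ from above. Put
$$y(s)=1-\sum_i\min(2\mu_i,s),\qquad\theta=\min(s/2,1/d),\qquad W(s)=\sum_{i\geq0}\big(y(s)-i\theta\big)_+.$$
Note that $W(s_0)=0$, and that
\begin{equation}\label{W}
W(s)\leq\frac{y(s)^2}{2\theta}+\frac{y(s)}2+\frac\theta8\qquad(s\leq s_0).
\end{equation}

\begin{prop}\label{upper}
For $s\geq\min(s_0/2,1/3)$ and every $j$, we have $\Phi_j(s)\leq\Phi_1(s)+W(s)$.
\end{prop}
\begin{proof}
By \eqref{layers}, it is enough to show that $1-\ch_i(s)\leq(y(s)-(i-2)\theta)_+$ for $i\geq2$. Put $i_1=\lfloor i/2\rfloor$, $i_2=\lceil i/2\rceil$ and $\sigma=s/2$. If $\ch_{i_1}(\sigma)+\ch_{i_2}(\sigma)\geq1$, then $\ch_i(s)=1$ by \eqref{kneser}. Otherwise Proposition~\ref{growth} applies to every step from $1$ to $i_2$, and \eqref{kneser} gives
$$\ch_i(s)\geq2\ch_1(\sigma)+(i-2)\theta=1-y(s)+(i-2)\theta.\qedhere$$
\end{proof}

\subsection{Final argument}\label{final}
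We show that Proposition~\ref{upper} contradicts the lower bounds of Section~\ref{sec:lower}. Let $\nu_1,\dots,\nu_n$ be as in Proposition~\ref{partials}.

By Proposition~\ref{upper} and \eqref{s0},
$$\Phi_{d-1}(s_0)\leq\Phi_1(s_0)=\sum_i\big(\min(2\mu_i,s_0)-\min(\mu_i,s_0)\big)\leq\sum_{\mu_i<s_0}\mu_i.$$
This is less than $\psi_{s_0}(\nu)$ for every $\nu>s_0$. So Proposition~\ref{partials} gives $\nu_1\leq s_0$, and Proposition~\ref{canonical}(i) applies with $\nu=s_0$. With $R=1/s_0$ and $w_j=\max(R\nu_j,1/2)$, we get
\begin{equation}\label{wj}
\tfrac12\leq w_j\leq1,\qquad\kappa R\leq\sum_{j=1}^nw_j\leq n.
\end{equation}

Put $\xi_i=R\mu_i$. Let $a$ be the number of $\xi_i\geq1/2$, and let $\eta$ be the sum of the other $\xi_i$. Equation \eqref{s0} reads $R=a+2\eta$. In particular $1\leq a\leq R\leq n$.

Let $s=\tau/R$ with $1/2\leq\tau\leq1$. Then
$$y(s)\leq1-\tau,\qquad R\Phi_1(s)=\sum_{i\leq a}(\xi_i-\tau)_+\geq a(1-\tau)+\eta,$$
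with equality on the right for $\tau=1/2$. The pairs $i\leq a<j$ in Proposition~\ref{flag} give
$$R\Phi_d(s)\geq\kappa R-n\tau+(n+1-a)R\Phi_1(s)-a\eta.$$
Together with Proposition~\ref{upper}, this yields
\begin{equation}\label{key}
RW(\tau/R)\geq\kappa R-n\tau+(n-a)\big(a(1-\tau)+\eta\big)-a\eta.
\end{equation}

\emph{First case: $R\leq3/2$.}
Here $a=1$ and $\mu_1=(R+1)/2R\geq5/6$. Take $s=1/3$, and put $v=\mu_1-2/3\in[1/6,1/3]$. Then $y(s)=2v$ and $\Phi_1(s)=v+1/3$. Also $\theta=1/d$, because $d\geq6$. The pairs $(1,j)$ in Proposition~\ref{flag}, with Proposition~\ref{upper} and \eqref{W}, give
$$\kappa-\frac23+nv\leq W(1/3)\leq v\Big(\frac{2d}3+1\Big)+\frac1{48}.$$
That is, $\kappa-11/16\leq v(2\kappa+7-n)/3$. If $\kappa=1$ and $n\geq100$, the right side is negative. If $\kappa\geq2$, it is at most $(2\kappa+5)/9<\kappa-11/16$. Both are impossible.

\emph{Second case: $R\geq3/2$, and $\kappa\geq2$ or $n\geq2R+12$.}
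For $\tau=1/2$, inequalities \eqref{key} and \eqref{W} give
$$\kappa R+\frac{n(R-1)}2-\frac{R^2}2\leq\max\Big(\frac{R^2}2,\frac{dR}8\Big)+\frac R4+\frac1{32}.$$
So one of the following holds:
$$\kappa R+\frac{n(R-1)}2\leq R^2+\frac R4+\frac1{32},\qquad(7\kappa-4)R+n(3R-4)\leq4R^2+\frac14.$$
If $\kappa\geq2$, then $n\geq2R$ by \eqref{wj}, and the left sides are at least $R^2+R$ and $6R^2+2R$. If $n\geq2R+12$, they are at least $R^2+6R-6$ and $6R^2+31R-48$. For $R\geq3/2$ both inequalities fail.

\emph{Third case: $\kappa=1$ and $100\leq n<2R+12$.}
Then $R>44$ and $d\leq12R/5$, so $\theta=s/2$ for $\tau\leq5/6$. Write $n=(1+\beta)R$ and $\eta=uR$. We have $0\leq\beta<1.3$ and $1/R\leq(1+\beta)/100$.

For $\tau=5/6$, \eqref{W} gives $RW\leq R^2/30+R/12+5/96$. Multiplying \eqref{key} by $30/R^2$, we get
\begin{equation}\label{A}
5\beta-1-20u(1-\beta)+100u^2\leq\frac{25\beta-2.4}R.
\end{equation}
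The left side is at least $5\beta-1-(1-\beta)^2$. This concave function exceeds the convex function $(25\beta-2.4)(1+\beta)/100$ at $\beta=0.31$ and at $\beta=1.3$. Hence $\beta<0.31$, and $R>76$.

Now take $\tau=2/3$. Since $R\Phi_1(s)\leq R\Phi_1(s_0/2)=R/2$, Proposition~\ref{upper} gives
\begin{equation}\label{U}
R\Phi_{d-1}(s)\leq\frac{R^2}6+\frac{2R}3+\frac1{24}.
\end{equation}
Put $\ell(w)=(a+1)(w-2/3)+\eta$. If $w_j>1/2$, then $R\psi_s(\nu_j)\geq\ell(w_j)$, because each $\xi_i$ with $i\leq a$ is at least $w_j-2/3$. So Proposition~\ref{partials} gives
$$R\Phi_{d-1}(s)\geq\sum_{w_j>1/2}\ell(w_j).$$
Suppose that $\ell(1/2)>0$. Then $\eta\geq R/8$ and $\ell(1)\geq3R/8$, so $\ell(w)\geq\frac34R(w-\frac12)$ on $[1/2,1]$. By \eqref{wj}, the sum is at least $\frac34R(R-n/2)>R^2/4$, contrary to \eqref{U}.

So $\ell(1/2)\leq0$, and the sum is at least $\sum_{j=1}^n\ell(w_j)\geq(a+1)(R-2n/3)+n\eta$. Comparing with \eqref{U} and multiplying by $6/R^2$, we get
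\begin{equation}\label{B}
1-4\beta+2u(1+7\beta)\leq\frac{4\beta+2.01}R.
\end{equation}
In particular $\beta>0.2$. Add $3/2$ times \eqref{B} to \eqref{A}, and minimise over $u$:
$$\frac12-\beta-\frac{(17-41\beta)^2}{400}\leq\frac{(31\beta+0.7)(1+\beta)}{100}.$$
The left side is concave and the right side is convex. At $\beta=0.2$ they equal $0.1064$ and $0.0828$. At $\beta=0.31$ they equal $0.1439\ldots$ and $0.1350\ldots$. So the inequality fails on $[0.2,0.31]$.

This contradiction completes the proof of Theorem~\ref{theo1}.\qed

\medskip
Outside this subsection we only used $n\geq2$ and $d\geq n+3$. The bound $100$ could be lowered by a finer computation, but not removed. For instance, when $n=9$ and $d=12$, the values $\mu_1=\dots=\mu_7=1/7$ and $\nu_j=1/9$ are compatible with Propositions~\ref{flag}, \ref{partials} and~\ref{upper}.

\section{Non-existence of sections}\label{sec:none}

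We return to ordinary degrees and heights. Let $k$, $\Theta$ and $C$ be given by Theorem~\ref{theo1}. We may assume that $k\geq n+1$.

\subsection{Height inequalities}
The condition $j_kF\notin\Theta$ is preserved when $F$ and $t$ are pulled back to a finite cover of $B$. Theorem~\ref{theo1} therefore applies to algebraic points of all degrees. In the height inequality of~\cite{mourougane} the exceptional set lies in a jet space. Here it is an explicit subset of $X$.

\begin{cor}
Assume \eqref{range} and $j_kF\notin\Theta$. Let $E\subset X$ be the closure of the union of the rational curves of degree at most $(n-3)/\kappa$ on $X_{\overline K}$. For every finite cover $\rho:B'\to B$ and every section $x$ of the induced family which does not lie in $E$,
$$\frac{h(x)}{\deg\rho}\leq C\Big(\frac{g(B')}{\deg\rho}+\deg F+\deg t\Big).$$
\end{cor}

When $X$ is smooth it is not uniruled, so $E\neq X$. For $d\geq2n$ the set $E$ is empty.

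\subsection{Proof of the main theorem}
Let $\deg\lambda\geq2g+k$. Fix a non-constant $t\in K$ and a point $b\in B$ at which $t$ is a local coordinate. The sections of $\lambda$ have arbitrary $k$-jets at $b$. So the forms $F\in H^0(B,\lambda)\otimes S_d$ which do not vanish at $b$, and whose $k$-jet at $b$ is not in $\Theta$, make up a non-empty Zariski open set $U_1$.

Fix an integer $e\geq\max\big(2g,\ C(\deg\lambda+g+\deg t)\big)$. If $F\in U_1$ has a section, then Theorem~\ref{theo1}, applied to a section of least height, shows that it has one of height at most $e$. Such a section is given by a line bundle $L$ of degree $e$ and a non-zero $x\in H^0(B,L)\otimes V$ with $F(x)=0$. Conversely, every such pair defines a section. The pairs $(L,[x])$ form a projective bundle over $\mathrm{Pic}^e(B)$. So the set $U_2$ of forms with no section of height at most $e$ is Zariski open.

It remains to see that $U_2$ is not empty. Choose $\phi_0,\dots,\phi_{n+1}\in H^0(B,\lambda)$, with $\phi_i$ vanishing to order exactly $i$ at $b$, and consider
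$$F=\phi_0x_0^d+\phi_1x_1^d+\dots+\phi_{n+1}x_{n+1}^d.$$
For $x_i\in K$, the non-zero terms have orders at $b$ which are distinct modulo $d$. So they cannot sum to zero, and this family has no section.

Hence $U_1\cap U_2$ is a non-empty Zariski open set of families without sections.\qed

\end{document}
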